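\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\renewcommand{\SS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Gg}{\mathbb{G}}
\newcommand{\ve}{\varepsilon}
\newcommand{\kdots}{,\ldots ,}
\newcommand{\GL}{{\rm GL}}
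\newcommand{\cross}{{\rm cr}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bk}{\mathbf{k}}

\title[Number fields without exceptional orders]{Number fields in which no order has two rational monogenizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Evertse proved that in a number field of degree $n\geq 5$ with $5$-transitive Galois group, all but finitely many orders have at most one rational monogenization. His proof gives no information on the exceptional orders. We show that for almost all number fields of degree $n\geq 5$, ordered by the height of a defining polynomial, there are no exceptional orders at all. The same holds for his theorem on quartic fields.

For every $n\geq 3$ we show further that almost all monogenic orders $\Zz[\alpha]$ have exactly one monogenization, that almost all number fields are not monogenic, and that in almost all fields the height of a reduced polynomial is bounded by a fixed power of its discriminant. All densities are taken with respect to height, and all exceptional sets are smaller by a power of the height. The proofs rest on a version of the method of Roth and Schmidt in which the approximations come from different number fields.
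\end{abstract}

\maketitle

\section{Introduction}\label{section1}

\textbf{Summary.} Finiteness theorems for unit equations show that most orders of a fixed number field have very few generators. They say nothing about any particular order, such as the ring of integers, because the finite exceptional set depends on the field in an unknown way. In this paper we let the field vary, and prove that the exceptional set is almost always empty.
\vskip0.2cm

\textbf{Background and results.} Let $K$ be a number field of degree $n$, with ring of integers $\OO_K$. A \emph{monogenization} of an order $\OO$ of $K$ is a class of elements $\beta$ with $\Zz[\beta]=\OO$, where $\beta$ is identified with $\pm\beta+a$ for $a\in\Zz$. To an arbitrary generator $\beta$ of $K$ one attaches the order
\[
\Zz_\beta:=\Zz[\beta]\cap\Zz[\beta^{-1}].
\]
This is the invariant ring of the primitive minimal polynomial of $\beta$, and it has the same discriminant as that polynomial. It equals $\Zz[\beta]$ if $\beta$ is integral, and it is unchanged under the fractional linear action of $\GL_2(\Zz)$ on $\beta$. Following Evertse \cite{E23}, a \emph{rational monogenization} of $\OO$ is a $\GL_2(\Zz)$-class of numbers $\beta$ with $\Zz_\beta=\OO$.

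An order of degree $n$ has at most $2^{5n^2}$ rational monogenizations \cite[Chap.~17]{EG17}. Within a fixed field much more is true, by the following results of B\'erczes, Evertse and Gy\H{o}ry \cite{BEG13} and of Evertse \cite{E23}. See also \cite{AS26} for monogenic quartic orders.

\begin{thmalpha}\label{thmA}
If $n\geq 3$, then all but finitely many orders of $K$ have at most two monogenizations.
\end{thmalpha}

\begin{thmalpha}\label{thmB}
If $n=4$, then all but finitely many orders of $K$ have at most two rational monogenizations. If $n\geq 5$ and the Galois group of the normal closure of $K$ is $5$-transitive, then all but finitely many have at most one.
\end{thmalpha}

Both theorems depend on the Subspace Theorem. Their proofs do not determine the exceptional orders, and the proof of Theorem \ref{thmB} does not bound their number. For varying $K$, Bhargava, Shankar and Wang \cite{BSW1,BSW2} and Arango-Pi\~neros et al.\ \cite{AGL26} showed that a typical polynomial shares its field with no essentially different polynomial \emph{of comparable height}. A second polynomial with the same ring might however be enormously larger. The bound of \cite[Thm.~14.1.1]{EG17} for its height is exponential in a power of the discriminant.

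We work with the two families used in \cite{BSW1,BSW2,AGL26}:
\begin{align*}
\PP(H)&:=\{a_0X^n+a_1X^{n-1}+\cdots+a_n\in\Zz[X]:\ |a_i|\leq H\},\\
\MM(H)&:=\{X^n+a_1X^{n-1}+\cdots+a_n\in\Zz[X]:\ |a_i|\leq H^i\}.
\end{align*}
Let $\FF$ be either of them. We say that a statement holds for \emph{almost all} $f\in\FF$ if there is $\delta>0$, independent of $H$, such that the proportion of $f\in\FF$ for which it fails is $O(H^{-\delta})$. Almost all $f$ are irreducible of degree $n$. We then write $\alpha$ for a root of $f$, $K_f$ for $\Qq(\alpha)$, and $L_f$ for the splitting field of $f$.

Our main result removes the exceptions from Theorem \ref{thmB}.

\begin{theorem}\label{thm1.1}
(i) Let $n=4$. Then for almost all $f\in\FF$, no order of $K_f$ has more than two rational monogenizations.
\\[0.15cm]
(ii) Let $n\geq 5$. Then for almost all $f\in\FF$, no order of $K_f$ has more than one rational monogenization, and none has more than two monogenizations.
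\end{theorem}

By \cite[Thm.~1.1]{AGL26}, the polynomials in $\PP(H)$ define $\gg H^{n+1}$ different fields. So a property of $K_f$ that holds for almost all $f\in\PP(H)$ holds for $100\%$ of all number fields of degree $n$, ordered by their smallest defining polynomial. For polynomials generating one of the fields in (ii), Hermite equivalence in the sense of \cite{BEGRS} is the same as $\GL_2(\Zz)$-equivalence, since Hermite equivalent polynomials have isomorphic invariant rings.

Next, we describe the generators of small index.

\begin{theorem}\label{thm1.2}
Let $n\geq 3$. There is $\eta>0$ such that for almost all $f\in\FF$ we have $[\OO_{K_f}:\Zz_\alpha]\leq H^\eta$, and every generator $\beta$ of $K_f$ with $[\OO_{K_f}:\Zz_\beta]\leq H^\eta$ has the following properties.
\\[0.1cm]
(i) $\beta$ is $\GL_2(\Qq)$-equivalent to $\alpha$.
\\[0.1cm]
(ii) If $\FF=\MM(H)$ and $\beta$ is integral, then $\beta\in\Qq+\Qq\alpha$.
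\\[0.1cm]
(iii) If $\FF=\PP(H)$, then $\beta$ is not integral.
\end{theorem}

Thus for almost all $f\in\MM(H)$, the only generators of $\Zz[\alpha]$ are the numbers $\pm\alpha+a$. By (iii), in every degree $n\geq 3$, $100\%$ of number fields ordered by their smallest defining polynomial are not monogenic. It also follows that almost no binary form of degree $n\geq3$ represents $1$. For $n=3$ this is mentioned as an open question in \cite[\S5.1]{SST}.

Evertse and Gy\H{o}ry conjectured that every polynomial in $\Zz[X]$ of degree $n$ and discriminant $D\neq0$ is $\GL_2(\Zz)$-equivalent to one with coefficients at most $c_1(n)|D|^{c_2(n)}$. See \cite{EG24} for the connection with the $abc$-conjecture. Evertse \cite{E93} proved such a bound with an ineffective $c_1$ depending on the splitting field. We prove the conjecture within almost all fields.

\begin{theorem}\label{thm1.3}
Let $n\geq 3$. There is $C=C(n)$ such that for almost all $f\in\FF$, every $g\in\Zz[X]$ of degree $n$ with a root generating $K_f$ is $\GL_2(\Zz)$-equivalent to a polynomial whose coefficients have absolute value at most $|D(g)|^C$.
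\end{theorem}

Our tool is the following result on unit equations. For a positive integer $b$, call a non-zero algebraic number $u$ a \emph{$b$-unit} if $bu$ and $bu^{-1}$ are both algebraic integers.

\begin{theorem}\label{thm1.4}
Let $n\geq 3$ and $k\geq 2$. There are $C,\eta>0$ such that the following holds for almost all $f\in\FF$. Let $b\geq1$, and let $u_1\kdots u_k\in L_f$ be $b$-units with
\begin{equation}\label{eq1.1}
u_1+\cdots+u_k=1
\end{equation}
and no vanishing subsum. Then all conjugates of $u_1\kdots u_k$ have absolute value at most $b^C$. If $b\leq H^\eta$, then $u_1\kdots u_k$ are rational.
\end{theorem}

We do not compute the exponents $\delta$. Our results do not decide whether a given field has exceptional orders, and they do not cover the ordering of fields by discriminant.

We briefly explain the method. The Subspace Theorem with moving targets of Ru and Vojta \cite{RV97} requires the targets to lie in one number field. With $m$ targets from unrelated fields of degree $r$, Siegel's lemma loses a factor $r^m$, which is fatal. We take the targets from the fields of polynomials $f+s_1\kdots f+s_m$ with small integers $s_i$. The roots of these polynomials are power series in the $s_i$ over a single algebra of rank $r$. We let the auxiliary polynomial depend on $f$ and on the $s_i$, and replace the usual vanishing conditions by vanishing to high order in the $s_i$. The factor $r$ then occurs only once.

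The framework of this argument is that of Schmidt \cite{S80}. Its zero estimates are Faltings' Product Theorem, in Evertse's form \cite{E95}, and a Wronskian argument going back to Dyson \cite{D47}. Auxiliary polynomials of large degree in a parameter occur in the work of Chudnovsky \cite{C83} on values of algebraic functions. Solutions of polynomial height need a separate argument. For these we interpolate on short intervals, in the spirit of Bombieri and Pila \cite{BP89}, and use the skewness of the ring of integers of $L_f$, which was exploited in \cite{AGL26}.

Section \ref{section2} collects some lemmas. Sections \ref{section3} and \ref{section4} deal with small and large heights, respectively. Theorem \ref{thm1.4} is proved in Section \ref{section5}, and Theorems \ref{thm1.1}--\ref{thm1.3} in Section \ref{section6}.

\section{Lemmas on typical polynomials}\label{section2}

Throughout, $n\geq3$, $r:=n!$, and $H$ is sufficiently large. Implied constants never depend on $H$ or $f$. We write $\|\cdot\|$ for the maximum norm, $h$ for the absolute logarithmic height, and $\Gg$ for the ring of Gaussian integers. Put $w:=2n-2$ if $\FF=\PP(H)$, and $w:=n(n-1)$, $a_0:=1$ if $\FF=\MM(H)$. Then $D(f)\ll H^w$ for $f\in\FF$. Let $D^\flat(f)$ be the product of the primes that divide $D(f)$ exactly once.

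Let $0<\rho<1/4$. We call $f\in\FF$ \emph{$\rho$-good}, or simply good, if $f$ has Galois group $S_n$, if $D^\flat(f)\geq H^{w-\rho}$, and, in the case $\FF=\PP(H)$, if $|a_0|\geq H^{1-\rho}$.

\begin{lemma}\label{lem2.1}
For every $\rho$, almost all $f\in\FF$ are $\rho$-good.
\end{lemma}

\begin{proof}
The assertion on the Galois group is the large sieve form of Hilbert's irreducibility theorem \cite{C81}, and that on $a_0$ is clear. As a polynomial in $a_n$, the discriminant has degree $n-1$ and leading coefficient $\pm n^na_0^{n-1}$. Hence $|D(f)|\geq H^{w-\rho/2}$ for almost all $f$. It remains to show that almost no $D(f)$ is divisible by $q^2$ with $q>H^{\rho/6}$.

The tail estimates \cite[Thm.~1.5]{BSW1} and \cite[Thm.~5]{BSW2} imply that for almost all $f$ there is no prime $p>H^{1/4}$ with $p^2\mid D(f)$. Passing to a divisor of $q$, we may therefore assume $H^{\rho/6}<q\leq H^{1/2}$. For such $q$, the proportion of $f$ with $q^2\mid D(f)$ is $\ll\pi(q)$, where $\pi(q)$ is the corresponding density modulo $q^2$. The function $\pi$ is multiplicative. As $D$ is a non-zero squarefree polynomial, we have the standard bounds $\pi(p^j)\ll\min(p^{-2},p^{-cj})$ with some $c>0$. So $\sum_q q^{c/8}\pi(q)$ converges, and the sum of $\pi(q)$ over $q>H^{\rho/6}$ is $\ll H^{-c\rho/48}$.
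\end{proof}

The polynomial $G:=X^n-X-1$ has Galois group $S_n$ \cite{O87}. We shall move $f$ along one of the paths
\begin{equation}\label{eq2.1}
f_s:=\begin{cases} f+sG&\text{if }\FF=\PP(H),\\ f-s^{n-1}X-s^n&\text{if }\FF=\MM(H),\end{cases}
\end{equation}
or along the path $f_s:=f+s$. Let $f$ be good. In each case $D(f_s)$ is a non-constant polynomial in $s$ of degree at most $w$. On the complex disc $|s|\leq H^{1/2}$ we have $D(f_s)=D(f)+O(H^{w-1/2})$, and the leading coefficient of $f_s$ has absolute value at least $1$. So the roots $\alpha_1(s)\kdots\alpha_n(s)$ of $f_s$ are distinct and holomorphic on this disc. This remains true if the free coefficients of $f$ are changed by complex numbers of absolute value at most $1$.

\begin{lemma}\label{lem2.2}
(i) Let $f$ be good. Every subfield of $L_f$ other than $\Qq$ is ramified at all primes dividing $D^\flat(f)$. In particular, the only roots of unity in $L_f$ are $\pm1$. Further, $|D_{K_f}|\geq D^\flat(f)$ and $|D_{L_f}|\geq D^\flat(f)^{r/2}$.
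\\[0.1cm]
(ii) Let $f$ be good and let $E\neq\Qq$ be a number field. There are $O(H^\rho)$ integers $s$ such that $f_s$ is good and $E\subseteq L_{f_s}$.
\\[0.1cm]
(iii) Let $\mathcal{E}\subseteq\FF$ and $M=\lfloor H^\delta\rfloor$ with $0<\delta\leq1/2$. Suppose that for almost all $f$, only $O(M^{3/4})$ of $f_1\kdots f_M$ lie in $\mathcal{E}$. Then almost no $f$ lies in $\mathcal{E}$.
\end{lemma}

\begin{proof}
(i) A prime $p\mid D^\flat(f)$ divides $D_{K_f}$ exactly once. So its inertia groups in $L_f$ are generated by transpositions. Together they generate $S_n$, and the assertions follow.

(ii) If $s_0$ is one such integer, then by (i), $D^\flat(f_{s_0})$ divides $D(f_s)$ for all the others. This leaves $O(H^\rho)$ values for $D(f_s)$.

(iii) Each map $f\mapsto f_s$ is a translation that moves a proportion $O(H^{-1/2})$ of $\FF$ out of $\FF$. Now count the pairs $(f,s)$ with $f_s\in\mathcal{E}$.
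\end{proof}

For $\lambda\in S_n$ put
\begin{equation}\label{eq2.2}
\omega_\lambda:=\prod_{j:\ \lambda(j)>\lambda(j+1)}\big(a_0\alpha_{\lambda(1)}\cdots\alpha_{\lambda(j)}\big),\qquad W:=(\sigma\omega_\lambda)_{\sigma,\lambda\in S_n}.
\end{equation}
The $\omega_\lambda$ are algebraic integers. For $a_0=1$ they are the descent monomials in $\alpha_1\kdots\alpha_n$, which form a basis of the polynomial ring over the ring of symmetric polynomials \cite{GS84}. Hence $(\det W)^2=c\,D(f)^{r/2}$ with a constant $c\neq0$. Let $n_\lambda$ be the number of indices $j$ in \eqref{eq2.2} if $\FF=\PP(H)$, and their sum if $\FF=\MM(H)$. Then
\begin{equation}\label{eq2.3}
\sigma\omega_\lambda\ll H^{n_\lambda},\quad \sum_\lambda n_\lambda=\frac{rw}{4},\quad \omega_{\rm id}=1,\quad n_\lambda\geq1\ \text{ for }\lambda\neq{\rm id}.
\end{equation}

The next lemma is a complex form of Davenport's lemma \cite[Chap.~IV]{S80}.

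\begin{lemma}\label{lem2.3}
Let $v_1\kdots v_N\in\Cc^N$, where $N\geq2$. Suppose that $\|v_l\|\leq\nu_l$ with $0<\nu_1\leq\cdots\leq\nu_N$, and that $|\det(v_1\kdots v_N)|\geq\nu_1\cdots\nu_N/\kappa$ with $\kappa\geq1$. Then $\Gg v_1+\cdots+\Gg v_{N-1}$ has a $\Gg$-basis $y_1\kdots y_{N-1}$ with $|y_{lj}|\leq\Theta_j$ for all $l,j$, where $(\Theta_1\kdots\Theta_N)$ is a permutation of
\[
c(N)\kappa\cdot(\nu_1\kdots\nu_{N-1},\nu_{N-1}).
\]
\end{lemma}

\begin{proof}
By Laplace expansion, we can order the coordinates so that all leading principal minors of $(v_{lj}/\nu_l)$ are $\gg1/\kappa$. Let $v_l^*\in v_l+\sum_{i<l}\Cc v_i$ have its first $l-1$ coordinates zero. Cramer's rule gives $\|v_l^*\|\ll\kappa\nu_l$. By subtracting $\Gg$-multiples of $v_{l-1}\kdots v_1$ from $v_l$ we obtain $y_l=v_l^*+\sum_{i<l}\mu_{li}v_i^*$ with $|\mu_{li}|\leq1$. Only the $v_i^*$ with $i\leq\min(j,l)$ contribute to $y_{lj}$.
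\end{proof}

\section{Elements of polynomial height}\label{section3}

In this section we prove the following two propositions, using the path \eqref{eq2.1}.

\begin{proposition}\label{prop3.1}
For every $C$ there is $\eta>0$ such that for almost all $f\in\FF$ the following holds. If $u\in L_f$ is a $b$-unit with $b\leq H^\eta$, and all conjugates of $u$ have absolute value at most $H^C$, then $u\in\Qq$.
\end{proposition}

\begin{proposition}\label{prop3.2}
For every $C$ there is $\eta>0$ such that for almost all $f\in\PP(H)$, the form $F(X,Y):=Y^nf(X/Y)$ satisfies $|F(x,y)|>H^\eta$ for all $(x,y)\in\Zz^2$ with $0<\|(x,y)\|\leq H^C$.
\end{proposition}

In both cases, many solutions along a path will be shown to come from one solution over $\Qq(s)$. We need two lemmas.

\begin{lemma}\label{lem3.3}
Given $N$ and $c\geq1$, there are $d$ and $\delta\in(0,1/4]$ with the following property. Let $A(s)$ be an invertible $N\times N$ matrix, holomorphic on $|s|\leq H^{1/2}$, such that the entries of $A$ and $A^{-1}$ are bounded there by $H^c$. Let $B_1\kdots B_N\in[H^{-c},H^c]$ satisfy $B_1\cdots B_N\geq H^{1/3}|\det A(0)|$. Then there is a non-zero $x\in\Gg[s]^N$, of degree less than $d$ and with coefficients $H^{O(1)}$, such that
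\[
|(A(s)x(s))_j|\leq B_j\quad\text{for } |s|\leq H^\delta,\ j=1\kdots N.
\]
\end{lemma}

\begin{proof}
Take integers $\ell\geq24c$ and $d\geq18cN\ell+6$, and put $\delta:=1/(Nd^2)$, $M:=H^\delta$. For $x$ of degree less than $d$, let $z=\sum_{i<d}z_is^i$ be the Taylor polynomial of $Ax$. The linear map $x\mapsto z$ has determinant $\det A(0)^d$. Consider the inequalities
\[
|z_{ij}|\leq\frac{B_j}{2dM^i}\quad(i<d-\ell),\qquad |z_{ij}|\leq\frac{H^{-5c}}{M^i}\quad(d-\ell\leq i<d).
\]
The product of the right-hand sides is $\gg(B_1\cdots B_N)^dH^{-6cN\ell-1}\geq H|\det A(0)|^d$. By Minkowski's theorem, there is a non-zero solution $x\in\Gg[s]^N$.

Now $x$ is the Taylor polynomial of $A^{-1}z$, so its coefficients are $H^{O(1)}$. By Cauchy's inequalities, for $|s|\leq M$ we have
\[
\|Ax-z\|\ll H^{2c}\sum_{i<d}\|z_i\|M^i(MH^{-1/2})^{d-i}\ll H^{3c-\ell/4}+H^{-3c}\ll H^{-3c}.
\]
The $j$-th coordinate of $z(s)$ is at most $B_j/2+O(H^{-5c})$, and the lemma follows.
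\end{proof}

\begin{lemma}\label{lem3.4}
Let $\varphi$ be a quotient of two polynomials in $\Zz[s]$ of degree $O(1)$ with coefficients $H^{O(1)}$. If $\varphi$ is not a polynomial, then it is integer-valued at $H^{o(1)}$ integers only.
\end{lemma}

\begin{proof}
Write $\varphi=p/q$ with $p,q\in\Zz[s]$ coprime. Their coefficients are still $H^{O(1)}$. If $\varphi(s)\in\Zz$, then $q(s)$ divides the resultant of $p$ and $q$. Now apply the divisor bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3.1}]
We shall apply Lemma \ref{lem3.3} with a constant $c$ depending only on $n$ and $C$. Let $\delta$ be the resulting exponent and $M:=\lfloor H^\delta\rfloor$. Choose $\rho,\eta\leq\delta/10$ sufficiently small in terms of $n$. Let $f$ be good, and consider the integers $s\in[1,M]$ such that $f_s$ is good and $L_{f_s}$ contains a counterexample $u_s$. By Lemmas \ref{lem2.1} and \ref{lem2.2}(iii), it suffices to show that there are $O(M^{3/4})$ of them.

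Fix such an $s$. We first construct a large box that contains no irrational integer of $L:=L_{f_s}$. By Lemma \ref{lem2.2}(i), the $\omega_\lambda(s)$ span a sublattice of $\OO_L$ of index $I\ll H^{r\rho/4}$. By \eqref{eq2.3}, the rows $v_\lambda$ of $W(s)^{-1}$ satisfy $\|v_\lambda\|\leq H^{-n_\lambda+r\rho}$. Apply Lemma \ref{lem2.3} to these rows, with $v_{\rm id}$ last and $\kappa=H^{2r^2\rho}$. We obtain vectors $y_l$ and bounds $\Theta_\sigma$, the latter depending on $s$ only through a permutation, with
\[
\prod_\sigma\Theta_\sigma\leq H^{-rw/4-1+O(\rho)}.
\]
Extend each $\sigma$ $\Gg$-linearly to $\OO_L\otimes\Gg$. For $\xi$ in this ring, $\sum_\sigma v_{\lambda\sigma}\,\sigma\xi$ is the coordinate of $\xi$ at $\omega_\lambda$. Hence $I\sum_\sigma y_{l\sigma}\,\sigma\xi\in\Gg$ for all $l$, and therefore
\begin{equation}\label{eq3.1}
|\sigma\xi|\leq H^{-r\rho}\Theta_\sigma^{-1}\ \text{ for all }\sigma\quad\Longrightarrow\quad\xi\in\Qq\otimes\Gg.
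\end{equation}

Since $|N_{L/\Qq}(u_s)|\geq b^{-r}$, we have $|\log|\sigma u_s||\ll\log H$. So we can divide the integers $s$ into $O(H^\eta(\log H)^r)$ classes, in each of which $b$ and the $\Theta_\sigma$ are constant and $U_\sigma\leq|\sigma u_s|<2U_\sigma$ with fixed $U_\sigma$. Suppose that some class $\SS$ has more than $M^{1/2}$ elements.

Apply Lemma \ref{lem3.3} with $A=W$ and $B_\sigma=U_\sigma H^{-r\rho}/(b\Theta_\sigma)$. This is allowed, since $\prod_\sigma B_\sigma\geq H^{rw/4+1-O(\rho+\eta)}$ and $\det W(0)\ll H^{rw/4}$. Put $Z:=\sum_\lambda x_\lambda\omega_\lambda$. For $s\in\SS$, \eqref{eq3.1} applies to $\xi=bZ(s)/u_s$. After replacing $x$ by its real or imaginary part, we have a non-zero $x\in\Zz[s]^r$ with
\[
Z(s)\in\Qq u_s\quad\text{for all }s\in\SS.
\]

Let $\LL$ be the splitting field of $f_s$ over $\Qq(s)$. One of $s^{-1}f_s(X)$ and $s^{-n}f_s(sX)$ reduces to $G$ at $s=\infty$. So already the decomposition group at infinity is $S_n$. Hence $\LL$ has degree $r$, and it has only one place above infinity. In particular, $Z$ is a non-zero element of $\LL$.

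Let $\sigma\in S_n$ and $Y:=\sigma Z/Z$. Then $Y(s)=\sigma u_s/u_s$ for all but $O(1)$ of the $s\in\SS$. At these $s$, the coefficients of the characteristic polynomial of $b^2Y$ over $\Qq(s)$ take integer values. By Lemma \ref{lem3.4} these coefficients are polynomials. Thus $Y$ is integral over $\Qq[s]$ and has norm $1$. Its divisor is supported on a single place, so $Y$ is constant. By Lemma \ref{lem2.2}(ii) this constant is rational, and so it is $\pm1$.

It follows that $u_s^2\in\Qq$ for some $s\in\SS$. Then $\Qq(u_s)$ is a quadratic field unramified outside $2b$, contrary to Lemma \ref{lem2.2}(i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3.2}]
Choose $\delta,M,\rho,\eta$ as before, and let $f$ be good. Let $f_s$ be good, with form $F_s$, and let $(x_s,y_s)$ be a counterexample. Then $y_s\neq0$. The roots of $f_s$ are $\ll H^\rho$, and their mutual distances are at least $H^{-O(\rho)}$. So the root $\alpha_j(s)$ nearest to $x_s/y_s$ satisfies $|x_s-\alpha_j(s)y_s|\leq H^{-1/2}|y_s|^{-1}$. As before, it suffices to exclude a set $\SS$ of more than $M^{1/2}$ such $s\leq M$, on which $j$ and $m:=F_s(x_s,y_s)$ are constant and $U\leq|y_s|<2U$.

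Lemma \ref{lem3.3} gives $p,q\in\Gg[s]$, not both zero, with
\[
|p(s)-\alpha_j(s)q(s)|\leq1/(5U),\qquad|q(s)|\leq H^{1/2}U/2
\]
for $|s|\leq M$. For $s\in\SS$ we get $|p(s)y_s-q(s)x_s|<1$, so $p(s)y_s=q(s)x_s$. Take real or imaginary parts and remove common factors. After discarding $O(1)$ values of $s$, we may assume that $p,q\in\Zz[s]$ are coprime.

Since $G$ has no rational root, $F_s(p(s),q(s))$ has degree $1+n\max(\deg p,\deg q)$ in $s$. Hence $mp^n/F_s(p,q)$ and $mq^n/F_s(p,q)$ are not both polynomials. But on $\SS$ they take the integer values $x_s^n$ and $y_s^n$. This contradicts Lemma \ref{lem3.4}.
\end{proof}

\section{Application of Roth's method}\label{section4}

In this section we identify $f$ with the vector $t\in\Zz^{n'}$ of its free coefficients, where $n'=n+1$ or $n$, and we write $t+s$ for the vector of $f+s$. The numbers $\theta_i:=a_0\alpha_i$ are the roots of the monic polynomial $\tilde f:=a_0^{n-1}f(X/a_0)\in\Zz[t,X]$. Let $\Delta(t)$ be the discriminant of $\tilde f$.

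Call an $N\times N$ matrix $\Lambda$ over the polynomial ring $\Zz[\theta_1\kdots\theta_n]$ \emph{admissible} if $(\det\Lambda)^2$ is a non-zero constant times a power of $\Delta$, and every permutation of the $\theta_i$ multiplies $\Lambda$ on the left by an element of $\GL_N(\Zz)$. Fix such a matrix, and put $\Lambda^*:=(\det\Lambda)^2\Lambda^{-1}$. Given an ordering of the roots, we regard $\Lambda$ and $\Lambda^*$ as functions of $t$.

Fix $\eta\in(0,1)$. We say that $f$ is \emph{exceptional at scale $T$} if, for some ordering of its roots, there are linearly independent $y_1\kdots y_N\in\Gg^N$ and $c_1\kdots c_N\in[-1,1]$ with $\sum_jc_j\leq-\eta$ such that
\begin{equation}\label{eq4.1}
|(\Lambda(t)y_l)_j|\leq e^{c_jT}\ \ (l<N,\ j\leq N),\qquad\|\Lambda(t)y_N\|\leq e^T,
\end{equation}
and such that the hyperplane spanned by $\Lambda(t)y_1\kdots\Lambda(t)y_{N-1}$ has an equation $\phi\cdot z=0$ with
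\begin{equation}\label{eq4.2}
\phi\in\Pp^{N-1}(L_f)\setminus\Pp^{N-1}(\Qq),\qquad h(\phi)\geq\eta T.
\end{equation}

\begin{proposition}\label{prop4.1}
There is $C=C(n,\Lambda,\eta)$ such that almost no $f\in\FF$ is exceptional at any scale $T\geq C\log H$.
\end{proposition}

We start with some reductions. For each $f$ in question, fix one scale $T\geq C\log H$ and one set of data as above. After rounding up the $c_j$, we may assume that $(c_1\kdots c_N)$ lies in a fixed finite set and that $\sum_jc_j\leq-\eta/2$. By \eqref{eq4.2}, some quotient of two coordinates of $\phi$ has height at least $\eta T/N$, and some such quotient is irrational. Dividing into finitely many cases, we may assume that the $c_j$ and the indices of these two quotients are the same for all $f$.

Let $\ve<\eta/(2N(N+10))$ be the reciprocal of an integer, and put
\[
\delta:=\ve^3/20,\qquad\rho:=\delta/2,\qquad M:=\lfloor H^\delta\rfloor.
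\]
We shall choose, in this order, a small $\gamma>0$, a large integer $m$, and a large $C$. In this section, constants implied by $O$ and $\ll$ depend only on $n$ and $\Lambda$. Those implied by $O_m$ and $\ll_m$ may also depend on $\eta,\ve,\gamma,m$.

Let $\RR=\Zz[t][\theta_1\kdots\theta_n]$ be the splitting algebra of $\tilde f$. It is free of rank $r$ over $\Zz[t]$. The Taylor expansions of the roots satisfy
\begin{equation}\label{eq4.3}
\theta_i(t+\Delta(t)^2\tau)\in\RR[[\tau]].
\end{equation}
Moreover, on a fixed basis of $\RR$, the coefficients of order $j$ have coordinates of degree $O(j+1)$ in $t$, with coefficients $e^{O(j+1)}$. Indeed, write the left-hand side of \eqref{eq4.3} as $\theta_i+\tilde f'(\theta_i)Y$. Since $\tilde f'(\theta_i)$ divides $\Delta$ in $\RR$, the equation for $Y$ takes the form $Y=\Pi(\tau,Y)$, with $\Pi$ a fixed polynomial in the ideal $(\tau,Y^2)$ of $\RR[\tau,Y]$. On iterating, each coefficient of order $j$ becomes a sum of $e^{O(j)}$ products of at most $2j$ coefficients of $\Pi$.

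Let $U\geq d_1\kdots d_m$ be positive integers, and put $E:=10mU/\ve^2$. Let $\bs=(s_1\kdots s_m)$ be variables, and let $x_i,z_i$ ($i=1\kdots m$) be blocks of $N$ variables. To a polynomial $P(t,\bs,x_1\kdots x_m)$, homogeneous of degree $d_i$ in $x_i$, we attach
\[
Q:=P\big(t,\bs,\Lambda^*(t+s_1)z_1\kdots\Lambda^*(t+s_m)z_m\big)=\sum_\bk Q_\bk(t,\bs)\prod_{i,j}z_{ij}^{k_{ij}}.
\]
Here the roots at $t+s_1\kdots t+s_m$ are all obtained by continuation from \emph{the same} ordering of the roots at $t$. Call $\bk=(k_{ij})$ \emph{balanced} if $|\sum_ik_{ij}/d_i-m/N|\leq\ve m$ for all $j$.

\begin{lemma}\label{lem4.2}
If $m$ is large enough, there is a non-zero such $P$, with integer coefficients $e^{O_m(U)}$, of degree at most $\gamma U$ in $t$ and at most $E$ in $\bs$, with the following property. For every ordering of the roots and every unbalanced $\bk$, the function $Q_\bk$ vanishes to order at least $E+10mU$ along $\bs=0$.
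\end{lemma}

\begin{proof}
Let $A$ be the number of all $\bk$. The number of unknown coefficients is $\gg A\binom{E+m}{m}(\gamma U)^{n'}$. By Hoeffding's inequality, at most $2Ne^{-2\ve^2m}A$ of the $\bk$ are unbalanced. By \eqref{eq4.3}, the coefficients of order less than $E+10mU$ of $Q_\bk(t,\Delta^2\bs)$ lie in $\RR$ and have degree $O(E)$ in $t$. So their vanishing amounts to
\[
\ll e^{-2\ve^2m}A\binom{E+10mU+m}{m}E^{n'}
\]
linear equations with integer coefficients $e^{O_m(U)}$. The ratio of equations to unknowns is
\[
\ll e^{-2\ve^2m}(1+\ve^2)^m\big(m/(\gamma\ve^2)\big)^{n'}.
\]
This is at most $1/2$ for large $m$, and Siegel's lemma applies.
\end{proof}

Fix a good $t^0$ and an ordering of its roots. Let $\SS$ be the set of integers $s\in[1,M]$ such that $t^0+s$ is good and exceptional, with data of the chosen type, and with the ordering of the roots obtained by continuation from $t^0$. Denote these data by $T(s)$, $y_l(s)$, $\phi(s)$.

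\begin{lemma}\label{lem4.3}
Let $\bs^0=(s_1^0\kdots s_m^0)\in\SS^m$ and $S:=U\log H$, and suppose that
\begin{equation}\label{eq4.4}
|d_iT(s_i^0)-S|\leq\ve S\quad\text{for } i=1\kdots m.
\end{equation}
Then every derivative of $Q$ with respect to $(t,\bs)$ of order at most $2\gamma U$, taken at $(t^0,\bs^0)$, lies in the ideal of $\Cc[z_1\kdots z_m]$ generated by the polynomials $(\phi(s_i^0)\cdot z_i)^{\lfloor\ve d_i\rfloor+1}$.
\end{lemma}

\begin{proof}
Put $t_i:=t^0+s_i^0$. Note that $d_i\leq2U/C$. Substitute
\begin{equation}\label{eq4.5}
z_i=\sum_{l=1}^N\zeta_{il}\Lambda(t_i)y_l(s_i^0)
\end{equation}
in $Q$, and expand in powers of $t-t^0$, $\bs-\bs^0$ and the $\zeta_{il}$. Let $q$ be the coefficient of a monomial of degree at most $2\gamma U$ in $(t-t^0,\bs-\bs^0)$ and at most $\ve d_i$ in each $\zeta_{iN}$. We have to show that $q=0$.

Since $\Lambda$ is admissible, the matrix $\Lambda^*(t_i+\tau)\Lambda(t_i)$ is invariant under permutations of the roots. So its Taylor coefficients are rational, and by \eqref{eq4.3} those of order $j$ have denominator dividing $\Delta(t_i)^{2j}$. Hence $q\prod_i\Delta(t_i)^{\lfloor4\gamma U\rfloor}\in\Gg$. If $\gamma$ is small enough, this gives
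\begin{equation}\label{eq4.6}
q=0\quad\text{or}\quad|q|\geq e^{-\ve mS}.
\end{equation}

The $Q_\bk$ are holomorphic for $\|t-t^0\|\leq1$, $\|\bs\|\leq H^{1/2}$. If $\gamma$ is small and $C$ is large, then on this polydisc
\[
|Q_\bk|\leq e^{O_m(U)}H^{O(\gamma U+mU/C)}\max(1,\|\bs\|)^E\leq e^{\ve mS}\max(1,\|\bs\|)^E.
\]
By our choice of $\delta$ we have $(2M)^E\leq e^{\ve mS}$. So for $\|\bs\|\leq2M$ we get $|Q_\bk|\leq e^{2\ve mS}$ for all $\bk$. For unbalanced $\bk$, Schwarz's lemma improves this to
\[
|Q_\bk|\leq e^{2\ve mS}(2MH^{-1/2})^{10mU}\leq e^{(2\ve-4)mS}.
\]
By Cauchy's inequalities, the Taylor coefficients of $Q_\bk$ at $(t^0,\bs^0)$ obey the same bounds.

After the substitution \eqref{eq4.5}, the coefficient of our monomial in the $\zeta_{il}$ in $\prod z_{ij}^{k_{ij}}$ is a sum of $e^{O_m(U)}$ terms. By \eqref{eq4.1} and \eqref{eq4.4}, each term is at most $e^{2mS}$. If $\bk$ is balanced, the logarithm of each term is at most
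\[
\sum_{i,j}k_{ij}c_jT(s_i^0)+2\ve\sum_id_iT(s_i^0)\leq\Big(-\frac{\eta}{2N}+(N+5)\ve\Big)mS.
\]
Summing over all $\bk$, we obtain $\log|q|\leq(-\eta/(2N)+(N+8)\ve)mS<-\ve mS$. By \eqref{eq4.6}, $q=0$.
\end{proof}

We pass from hyperplanes to points as follows. Suppose that the coordinates are numbered so that $\phi_1(s)\neq0$, and put $\xi(s):=-\phi_2(s)/\phi_1(s)$. Let $Q'\neq0$ be either $Q$, or a derivative of $Q$ with respect to $t$ of order at most $\gamma U$, taken at $t=t^0$. View $Q'$ as a polynomial in the $z_{ij}$ with $j\geq3$, and take the non-zero coefficient of a monomial of least total degree. Setting $z_{i1}=\xi_i$ and $z_{i2}=1$ in it, we obtain a non-zero function $R$, polynomial of degree at most $d_i$ in $\xi_i$.

Differentiate with respect to the $z_{i1}$ in Lemma \ref{lem4.3}, restrict to the hyperplanes $\phi(s_i^0)\cdot z_i=0$, and compare coefficients of the chosen monomial. Assuming \eqref{eq4.4}, we find:
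\begin{equation}\label{eq4.7}
\parbox{0.8\textwidth}{all derivatives of $R$ of order at most $\ve d_i$ in each $\xi_i$, and of total order at most $\gamma U$ in the other variables, vanish at the point given by $t^0$, $\bs^0$ and $\xi_i=\xi(s_i^0)$.}
\end{equation}

We use the following qualitative form of the Product Theorem, see \cite[\S1, Corollary]{E95}. The height of a variety is the height of its Chow form.

\begin{lemma}\label{lem4.4}
Given $m$, $n_0$ and $\omega>0$, there is $\Omega\geq1$ with the following property. Let $\Phi\in\Zz[v_1\kdots v_{n_0},\xi_1\kdots\xi_m]$ be non-zero, of degree at most $D_0$ in $v$ and at most $D_i$ in $\xi_i$, where $D_{i-1}\geq\Omega D_i$ for $i=1\kdots m$. Suppose that all derivatives $\partial_v^{a}\partial_{\xi_1}^{j_1}\cdots\partial_{\xi_m}^{j_m}\Phi$ with $|a|/D_0+\sum_ij_i/D_i\leq\omega$ vanish at an algebraic point. Then this point lies in a proper subvariety $Z_0\times\cdots\times Z_m$ of $\Pp^{n_0}\times(\Pp^1)^m$, where each $Z_i$ is irreducible of degree at most $\Omega$, is defined over a field of degree at most $\Omega$, and satisfies
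\[
D_ih(Z_i)\leq\Omega(D_0+\log\|\Phi\|).
\]
\end{lemma}

\begin{lemma}\label{lem4.5}
There are $\Omega\geq1$ and a non-zero $\Xi\in\Zz[t,\bs]$, both independent of $H$ and $t^0$, such that $\Xi(t^0,\bs^0)=0$ whenever $\bs^0\in\SS^m$ and $T(s_{i+1}^0)\geq2\Omega T(s_i^0)$ for all $i<m$.
\end{lemma}

\begin{proof}
Number the coordinates so that $h(\xi(s))\geq\eta T(s)/N$. Take $U$ large, choose $d_i$ with \eqref{eq4.4}, and form $R$ from $Q'=Q$. The coefficients of $R$ lie in the extension of $\Qq(t,\bs)$ generated by the roots at $t+s_1\kdots t+s_m$, which has degree at most $r^m$. They are integral over $\Zz[t,\bs]$. So the norm $\Phi$ of $R$ is a non-zero polynomial in $\Zz[t,\bs,\xi_1\kdots\xi_m]$.

The roots grow at most polynomially in $(t,\bs)$. Hence $\log\|\Phi\|\ll_mU$, and the degrees of $\Phi$ are at most $D_0:=cU$ and $D_i:=r^md_i$, with an integer $c\ll_m1$. All conjugates of $R$ are holomorphic at the point in \eqref{eq4.7}, so $\Phi$ satisfies \eqref{eq4.7} as well. Let $\Omega$ be given by Lemma \ref{lem4.4} for $\omega:=\min(\gamma/c,\ve r^{-m})$. The conditions on the degrees hold if $C$ is large.

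If some $Z_i$ with $i\geq1$ were a point, we would have $d_ih(\xi(s_i^0))\ll_mU$. But the left-hand side is at least $\eta U(\log H)/(2N)$. So $Z_0$ is a proper subvariety. Its degree, its height and the degree of its field of definition are all $O_m(1)$. By Northcott's theorem there are only finitely many such varieties, and we let $\Xi$ vanish on all of them.
\end{proof}

\begin{lemma}\label{lem4.6}
For every $T$, there are $O_m(H^\rho)$ elements $s\in\SS$ with $T\leq T(s)\leq(1+\ve/2)T$.
\end{lemma}

\begin{proof}
Now number the coordinates so that $\xi(s)\notin\Qq$. By Lemma \ref{lem2.2}(ii), each value of $\xi(s)$ is taken $O(H^\rho)$ times. So it suffices to show that a set $\SS'$ of such $s$, on which $\xi$ is injective, has cardinality $J\ll_m1$.

Take $U$ large and all $d_i$ equal to $d:=\lfloor S/T\rfloor$. Then \eqref{eq4.4} holds for every $\bs^0\in(\SS')^m$. Choose a derivative with respect to $t$ of least order that does not annihilate $P$ at $t=t^0$. Its order is at most $\gamma U$. By Leibniz's rule, the same derivative $Q'$ of $Q$ is non-zero at $t^0$, and it arises from that of $P$ by the substitution $x_i=\Lambda^*(t^0+s_i)z_i$. Form $R(\bs,\xi_1\kdots\xi_m)$ from this $Q'$.

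If all variables of $R$ except one pair $(s_i,\xi_i)$ are given fixed values, we obtain a function $R_1(s,\xi)$ of the following type. It is a polynomial of degree at most $d$ in $\xi$, whose coefficients are complex polynomials of degree $O(E)$ in $s$ and the roots $\theta_j(t^0+s)$. Put $\mu:=\lfloor\gamma U/m\rfloor+1$ and $\nu:=\lfloor\ve d\rfloor+1$. We claim that if $J$ is large, then for each non-zero $R_1$ of this type there are $s\in\SS'$, $a<\mu$ and $j<\nu$ with
\[
\partial_s^a\partial_\xi^jR_1(s,\xi(s))\neq0.
\]
Applying this to the $m$ pairs of variables in turn contradicts \eqref{eq4.7}.

Suppose that the claim fails for $R_1$. Write $R_1=\sum_{l=1}^k\varphi_l(s)\psi_l(\xi)$ with $k$ minimal. Then $k\leq d+1\leq\mu/2$ if $C$ is large, and the Wronskians $W_\varphi$, $W_\psi$ are non-zero. For $s\in\SS'$, let $k_s$ be the rank of the $\psi_l$ modulo $(\xi-\xi(s))^\nu$. After a change of basis, $k-k_s$ of the $\psi_l$ vanish to order at least $\nu$ at $\xi(s)$, and the $k_s$ functions $\varphi_l$ with the other indices vanish to order at least $\mu$ at $s$. Thus
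\[
{\rm ord}_sW_\varphi\geq k_s\mu/2,\qquad{\rm ord}_{\xi(s)}W_\psi\geq(k-k_s)(\nu-k_s).
\]

The function $\Delta(t^0+s)^{k^2}W_\varphi$ is a polynomial of degree $O(kE)$ in $s$ and the roots. Its norm to $\Cc[s]$ has degree $O(kE)$. Hence $\sum_{s\in\SS'}k_s\ll kE/\mu\ll_mk$. If $J$ is large, then at least half of the $s\in\SS'$ have $k_s\leq\ve k/4\leq\min(k,\nu)/2$. This gives $Jk\nu/8\leq\deg W_\psi\leq kd$. So $J\leq8/\ve$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4.1}]
Almost all $t^0$ are good and satisfy $\Xi(t^0,\bs)\not\equiv0$. Take such a $t^0$. By Lemma \ref{lem4.6}, there are $O_m(H^\rho|\SS|^{m-1})$ tuples in $\SS^m$ in which two of the scales differ by a factor less than $2\Omega$. By Lemma \ref{lem4.5}, every other tuple is a permutation of a zero of $\Xi(t^0,\bs)$, and $\SS^m$ contains $O_m(|\SS|^{m-1})$ such zeros. Hence $|\SS|\ll_mH^\rho\ll M^{1/2}$. Now sum over the $r$ orderings of the roots, and apply Lemmas \ref{lem2.1} and \ref{lem2.2}(iii).
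\end{proof}

\section{Proof of Theorem \ref{thm1.4}}\label{section5}

Let $f$ be good and $L:=L_f$. Take a solution of \eqref{eq1.1} as in the theorem, and put $u_0:=-1$ and $T:=\max_{\sigma,j}|\log|\sigma u_j||$. It suffices to prove that, for almost all $f$, every solution satisfies
\begin{equation}\label{eq5.1}
T\leq C_1\log(bH)
\end{equation}
with a constant $C_1$. Indeed, take $\eta\leq1$ from Proposition \ref{prop3.1} with $C=2C_1$. If $b\leq H^\eta$, then the $u_j$ are rational, and so $|u_j|\leq b$. Otherwise \eqref{eq5.1} gives $T\ll\log b$.

Assume that \eqref{eq5.1} fails, with $C_1$ large. We show that $f$ is then exceptional in the sense of Section \ref{section4}. We write $x\lesssim y$ for $x\leq(bH)^{O(1)}y$, and $x\approx y$ for $x\lesssim y\lesssim x$.
\\[0.2cm]
{\bf Step 1.} \emph{A gap between successive minima.}
\\[0.1cm]
Let $V:=\{x\in L^{k+1}:\,x_0+\cdots+x_k=0\}$. Let $\Gamma\subset V$ be the lattice of those $x$ for which $x_1\kdots x_k$ lie in the $\Zz$-span of the descent monomials in $\theta_1\kdots\theta_n$. This span has index $\lesssim1$ in $\OO_L$, and it identifies $\Gamma$ with $\Zz^{N_1}$, where $N_1:=rk$. For each $\sigma\in S_n$ choose an index $j(\sigma)$ that maximizes $|\sigma u_j|$, making the same choice for complex conjugate embeddings. The linear forms $\sigma x_j$ with $j\neq j(\sigma)$ are the rows of an admissible matrix $\Lambda_1$, taken from a finite set. We have $|\det\Lambda_1|\approx1$.

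Let $\lambda_1\leq\cdots\leq\lambda_{N_1}$ be the successive minima of $\Gamma$ for the norm
\[
\|x\|_u:=\max_{\sigma,\ j\neq j(\sigma)}|\sigma(x_j/u_j)|,
\]
attained at independent vectors $x^{(1)}\kdots x^{(N_1)}$. Note that $|\sigma(x_j/u_j)|\leq k\|x\|_u$ holds for $j=j(\sigma)$ as well. For $x\in\Gamma$ the numbers $bx_j/u_j$ are integral, and $\Gamma$ contains a non-zero multiple of $u$ of norm $\lesssim1$. So $\lambda_1\approx1$. Clearly $\lambda_{N_1}\lesssim e^T$. Since $|N_{L/\Qq}(u_j)|\approx1$, Minkowski's second theorem gives
\begin{equation}\label{eq5.2}
\lambda_1\cdots\lambda_{N_1}\asymp\frac{|\det\Lambda_1|}{\prod_{\sigma,\,j\neq j(\sigma)}|\sigma u_j|}\approx\prod_\sigma\max_j|\sigma u_j|\gtrsim e^T.
\end{equation}

Let $\vartheta>0$ be sufficiently small in terms of $n$ and $k$, and let $C_1$ be large in terms of $\vartheta$. By \eqref{eq5.2} there is a least $q$ with $\lambda_{q+1}\geq e^{\vartheta T}\lambda_q$, and we have $\lambda_q\leq e^{N_1\vartheta T}$. Let $V'$ be the $\Qq$-span of $x^{(1)}\kdots x^{(q)}$. It contains $u$. There is a $\Qq$-basis of $L$ whose elements map $\Gamma$ into itself and increase norms by a factor $\lesssim1$. So the gap forces $V'$ to be an $L$-subspace of $V$.
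\\[0.2cm]
{\bf Step 2.} \emph{The subspace $V'$ has large height and is not defined over $\Qq$.}
\\[0.1cm]
Choose an $L$-basis of $V'$ among $x^{(1)}\kdots x^{(q)}$, with Pl\"ucker coordinates $p_I$ for $I\subset\{0\kdots k\}$. The numbers $b^kp_I/\prod_{j\in I}u_j$ are algebraic integers with conjugates $e^{O(\vartheta T)}$. So whenever $p_I\neq0$,
\begin{equation}\label{eq5.3}
h\Big(p_I\Big/\prod_{j\in I}u_j\Big)\ll\vartheta T.
\end{equation}
Fix $I$ with $p_I\neq0$. Form a graph on $\{0\kdots k\}$ by joining $i\in I$ to $j\notin I$ if $p_{I'}\neq0$, where $I'=(I\setminus\{i\})\cup\{j\}$. The space $V'$ is defined by equations expressing each $x_j$ with $j\notin I$ in terms of its neighbours. So if we keep the coordinates of $u$ on one connected component and set the others equal to zero, we obtain a vector in $V'\subset V$. Since \eqref{eq1.1} has no vanishing subsum, the graph is connected.

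Some $u_j/u_0$ has height at least $T/r$. So there is an edge with $h(u_j/u_i)\geq T/(rk)$. By \eqref{eq5.3}, the number $\xi:=p_{I'}/p_I$ satisfies $h(\xi)\geq T/(2rk)$, while $h(N_{L/\Qq}(\xi))\ll\vartheta T$. In particular, $\xi\notin\Qq$.
\\[0.2cm]
{\bf Step 3.} \emph{Passage to a hyperplane.}
\\[0.1cm]
Let $\Lambda$ be the $(N_1-q)$-th exterior power of $\Lambda_1$, of size $N$, say. It is admissible. Each row of $\Lambda$ is an exterior product of forms $\sigma x_i$. For the $j$-th row, let $Y_j$ be the product of the corresponding $|\sigma u_i|$. Let $\hat x_1\kdots\hat x_N$ be the exterior products of $N_1-q$ of the $x^{(l)}$, ordered so that the corresponding products of minima $\nu_1\kdots\nu_N$ increase. Then $\nu_{N-1}/\nu_N=\lambda_q/\lambda_{q+1}$.

The vectors $v_l:=((\Lambda\hat x_l)_j/Y_j)_j$ satisfy $\|v_l\|\ll\nu_l$. By \eqref{eq5.2},
\[
|\det(v_1\kdots v_N)|\gg\nu_1\cdots\nu_N\approx(Y_1\cdots Y_N)^{-1}.
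\]
Lemma \ref{lem2.3} yields a basis $y_1\kdots y_{N-1}$ of $\Gg\hat x_1+\cdots+\Gg\hat x_{N-1}$ with
\[
|(\Lambda y_l)_j|\leq\Theta_jY_j,\qquad\prod_j\Theta_jY_j\lesssim e^{-\vartheta T}.
\]
Put $y_N:=\hat x_N$. All of $(\Theta_jY_j)^{\pm1}$ and $\|\Lambda y_N\|$ are at most $e^{cT}$, with $c=c(n,k)\geq1$.

The vectors $y_1\kdots y_{N-1}$ span the kernel of exterior multiplication by $x^{(1)}\wedge\cdots\wedge x^{(q)}$. So up to signs, the equation $\phi$ of the span of $\Lambda y_1\kdots\Lambda y_{N-1}$ is the Pl\"ucker point of $V'\otimes_\Qq\Cc$ in the coordinates given by $\Lambda_1$. This is the Segre product of the Pl\"ucker points of the spaces $\sigma V'$, each taken in the coordinates $x_j$ with $j\neq j(\sigma)$. By Step 2, $\phi$ is defined over $L$ but not over $\Qq$, and $h(\phi)\gg T$.

Thus $f$ is exceptional at scale $cT$, for one of finitely many $\Lambda$, and with a value of $\eta$ depending only on $n$ and $k$. If $C_1$ is large enough, Proposition \ref{prop4.1} shows that this happens for almost no $f$. \qed

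\section{Proof of Theorems \ref{thm1.1}--\ref{thm1.3}}\label{section6}

Let $f$ be good, $K:=K_f$ and $L:=L_f$. We assume that $f$ satisfies the conclusions of the finitely many instances of Theorem \ref{thm1.4} and Propositions \ref{prop3.1} and \ref{prop3.2} used below. The conjugates of $\beta\in K$ are denoted by $\beta_1\kdots\beta_n$, and brackets denote fractional ideals of $\OO_L$. For distinct indices put
\[
\cross_{ijkl}(\beta):=\frac{(\beta_i-\beta_j)(\beta_k-\beta_l)}{(\beta_i-\beta_k)(\beta_j-\beta_l)},\qquad\text{so that}\quad\cross_{ijkl}(\beta)+\cross_{ilkj}(\beta)=1.
\]
For an order $\OO$ of $K$, let $\fd_{ij}(\OO)$ be the ideal of $\OO_L$ generated by the $\xi_i-\xi_j$ with $\xi\in\OO$. We take the following facts from \cite[Section 2]{E23}.

\begin{lemma}\label{lem6.1}
Let $\beta,\beta'$ be generators of $K$.
\\[0.1cm]
(i) We have $[\beta_i-\beta_j]=[1,\beta_i][1,\beta_j]\fd_{ij}(\Zz_\beta)$. Consequently, $\prod_{i\neq j}\fd_{ij}(\Zz_\beta)=[D(\Zz_\beta)]$.
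\\[0.1cm]
(ii) If $n=3$, or if $\beta$ and $\beta'$ have the same cross ratios, then $\beta$ and $\beta'$ are $\GL_2(\Qq)$-equivalent. If in addition $\Zz_\beta=\Zz_{\beta'}$, then they are $\GL_2(\Zz)$-equivalent.
\end{lemma}

Let $\XX$ be the lattice of integer vectors $\chi=(\chi_{ij})$, indexed by unordered pairs, with $\sum_{j\neq i}\chi_{ij}=0$ for all $i$. For $n\geq4$, $\XX\otimes\Qq$ is the irreducible representation of $S_n$ belonging to the partition $(n-2,2)$. It is spanned by the exponent vectors of the cross ratios. For generators $\beta,\beta'$ of $K$, we define an equivariant homomorphism $\psi:\XX\to L^*$ by
\begin{equation}\label{eq6.1}
\psi(\chi):=\prod_{i<j}\Big(\frac{\beta_i'-\beta_j'}{\beta_i-\beta_j}\Big)^{\chi_{ij}}.
\end{equation}
Among its values are the quotients $\cross_{ijkl}(\beta')/\cross_{ijkl}(\beta)$, which are all conjugate. If one of them is rational, then they are all equal, and the linear relation between cross ratios gives
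\begin{equation}\label{eq6.2}
\frac{\cross_{1234}(\beta')}{\cross_{1234}(\beta)}\in\Qq\quad\Longrightarrow\quad\beta,\beta'\text{ have the same cross ratios.}
\end{equation}

Applying Theorem \ref{thm1.4} with $b=1$ to a minimal vanishing subsum, we obtain:
\begin{equation}\label{eq6.3}
\parbox{0.8\textwidth}{in a vanishing sum of boundedly many units of $\OO_L$, two of the terms cancel.}
\end{equation}

\begin{lemma}\label{lem6.2}
Let $\XX'$ be a lattice with an action of $S_n$ such that $\XX'\otimes\Qq$ is irreducible, and let $\chi_1,\chi_2\in\XX'$ be linearly independent. Let $\psi,\psi':\XX'\to\OO_L^*$ be equivariant homomorphisms such that the points
\[
(1,1),\quad(\psi(\chi_1),\psi(\chi_2)),\quad(\psi'(\chi_1),\psi'(\chi_2))
\]
lie on a line. Then one of $\psi$, $\psi'$, $\psi/\psi'$ takes only the values $\pm1$.
\end{lemma}

\begin{proof}
The hypothesis says that a $3\times3$ determinant vanishes. Applying \eqref{eq6.3} to its six terms, we find that $(\chi,\chi')\mapsto\psi(\chi)\psi'(\chi')$ is not injective modulo $\pm1$. Irreducible rational representations of $S_n$ are absolutely irreducible. So by Schur's lemma there are coprime integers $a,a'$ with $\psi^{a'}=\pm\psi'^{\,a}$. Hence $\psi=\pm\upsilon^a$ and $\psi'=\pm\upsilon^{a'}$ for an equivariant homomorphism $\upsilon:\XX'\to\OO_L^*$.

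If the lemma is false, then $0,a,a'$ are distinct and $\upsilon$ is injective modulo $\pm1$. The terms of the determinant are then $\pm\upsilon(i\chi_1+j\chi_2)$, where $(i,j)$ runs through the ordered pairs of distinct elements of $\{0,a,a'\}$. No two of these cancel, contrary to \eqref{eq6.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
If $\Zz_\beta=\Zz_{\beta'}$, then by Lemma \ref{lem6.1}(i) the homomorphism \eqref{eq6.1} takes its values in $\OO_L^*$. If these values are all $\pm1$, then $\beta$ and $\beta'$ are $\GL_2(\Zz)$-equivalent, by \eqref{eq6.2} and Lemma \ref{lem6.1}(ii).

(i) Let $\Zz_\beta=\Zz_{\beta'}=\Zz_{\beta''}$, and let $\psi,\psi'$ belong to the pairs $(\beta,\beta')$, $(\beta,\beta'')$. Let $\chi_1,\chi_2$ be the exponent vectors of $\cross_{1234}$ and $\cross_{1432}$. The three points in Lemma \ref{lem6.2} lie on the line $\cross_{1234}(\beta)x+\cross_{1432}(\beta)y=1$. So two of $\beta,\beta',\beta''$ are $\GL_2(\Zz)$-equivalent.

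(ii) Let $\Zz_\beta=\Zz_{\beta'}$. The vectors in $\XX$ supported on the indices $1\kdots5$ form a lattice of rank $5$, with basis $\chi_1\kdots\chi_5$, say. The five numbers $\psi(\chi_i)$ are fixed rational functions of four quantities, namely two cross ratios of $\beta$ and two of $\beta'$. So they satisfy a fixed non-trivial polynomial equation over $\Zz$. Write this equation as a vanishing sum of signed monomials, with repetitions, in which no monomial occurs with both signs. By \eqref{eq6.3}, we have $\psi(\chi)=\pm1$ for some $\chi\neq0$. Since $\XX\otimes\Qq$ is irreducible, all values of $\psi$ are $\pm1$. Hence $\beta$ and $\beta'$ are $\GL_2(\Zz)$-equivalent.

Next, let $\Zz[\beta]=\Zz[\beta']=\Zz[\beta'']$ be an order of $K$. By what we just proved, $\beta'$ and $\beta''$ are images of $\beta$ under $\GL_2(\Zz)$, with denominators $u=c\beta+d$ and $u'=c'\beta+d'$, say. The numbers $u_iu_j=\pm(\beta_i-\beta_j)/(\beta_i'-\beta_j')$ are units. So $u$ is a unit, and likewise $u'$. Moreover, $1,u,u'$ are linearly dependent over $\Qq$. Apply Lemma \ref{lem6.2} to the lattice $\{\chi\in\Zz^n:\sum_i\chi_i=0\}$, the homomorphisms $\prod_iu_i^{\chi_i}$ and $\prod_iu_i'^{\,\chi_i}$, and the two vectors that give $u_2/u_1$ and $u_3/u_1$. We find that one of $u$, $u'$, $u/u'$ has rational square. This number is rational, since $K$ has no quadratic subfield. So two of $\beta,\beta',\beta''$ define the same monogenization.
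\end{proof}

For the remaining two proofs, let $\beta$ generate $K$ and put $D_\beta:=|D(\Zz_\beta)|$. By Lemma \ref{lem6.1}(i), the cross ratios of $\beta$ are $D_\beta$-units. So Theorem \ref{thm1.4} with $k=2$ gives
\begin{equation}\label{eq6.4}
\big|\log|\cross_{ijkl}(\beta)|\big|\ll\log D_\beta.
\end{equation}
If $\beta$ is integral, the same argument applies to the quotients $(\beta_i-\beta_j)/(\beta_i-\beta_l)$. As $\prod_{i\neq j}|\beta_i-\beta_j|=D_\beta$, it follows that
\begin{equation}\label{eq6.5}
\big|\log|\beta_i-\beta_j|\big|\ll\log D_\beta\quad\text{if $\beta$ is integral.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
Let $\eta$ be small and take $\rho=\eta$. By Lemma \ref{lem2.2}(i), the index of $\Zz_\alpha$ in $\OO_K$ is $\ll H^{\eta/2}$. Let $I\leq H^{2\eta}$ be the product of the indices of $\Zz_\alpha$ and $\Zz_\beta$. Then $I\Zz_\alpha\subseteq\Zz_\beta$ and $I\Zz_\beta\subseteq\Zz_\alpha$. Hence the ideals
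\begin{equation}\label{eq6.6}
I\cdot\big(\fd_{ij}(\Zz_\beta)/\fd_{ij}(\Zz_\alpha)\big)^{\pm1}
\end{equation}
are integral. Further, $D_\alpha,D_\beta\leq H^{w+1}$.

(i) We may assume that $n\geq4$. The number $\cross_{1234}(\beta)/\cross_{1234}(\alpha)$ is an $I^4$-unit, and by \eqref{eq6.4} its conjugates are $H^{O(1)}$. By Proposition \ref{prop3.1} it is rational. Now use \eqref{eq6.2} and Lemma \ref{lem6.1}(ii).

(ii) The number $c:=(\beta_1-\beta_2)/(\alpha_1-\alpha_2)$ is an $I$-unit, and by \eqref{eq6.5} its conjugates are $H^{O(1)}$. So $c\in\Qq$, and all conjugates of $\beta-c\alpha$ coincide.

(iii) Suppose that $\beta$ is integral. By (i), there are coprime integers $x,y$ and $c\in\Qq^*$ with
\begin{equation}\label{eq6.7}
\beta_i-\beta_j=\frac{c(\alpha_i-\alpha_j)}{(x-\alpha_iy)(x-\alpha_jy)}\quad\text{for all }i\neq j.
\end{equation}
The ideals $\fa_i:=[x-\alpha_iy]/[1,\alpha_i]$ are integral. Their product, multiplied by the content of $f$, is $[F(x,y)]$. By \eqref{eq6.6} and \eqref{eq6.7}, $\fa_i$ divides $I^2\fa_j$ for all $i,j$. So $\fa_i$ divides $I^2\fg$, where $\fg:=\fa_1+\cdots+\fa_n$.

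Both $x(\alpha_i-\alpha_j)$ and $y(\alpha_i-\alpha_j)$ lie in $\fg[1,\alpha_i][1,\alpha_j]$. Hence $\fg$ divides every $\fd_{ij}(\Zz_\alpha)$, and $\fg^{n(n-1)}$ divides $D(f)$. The prime ideals dividing $D^\flat(f)$ occur in $D(f)$ with exponent $2$ only. So $\fg$ divides the integer $D(f)/D^\flat(f)$, which is $\ll H^\eta$. The content of $f$ divides this integer too. Therefore $|F(x,y)|\leq H^{O(\eta)}$.

Finally, by \eqref{eq6.5} and \eqref{eq6.7}, the quotients $|x-\alpha_iy|/|x-\alpha_jy|$ are $H^{O(1)}$. Together with the bound for $F(x,y)$, this gives $\|(x,y)\|\leq H^{O(1)}$, with an exponent independent of $\eta$. For small $\eta$ this contradicts Proposition \ref{prop3.2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
We may assume that $g$ is primitive with positive leading coefficient. Let $\beta$ be a root of $g$ that generates $K$, so that $|D(g)|=D_\beta$. Factor the binary form of $g$ as $\prod_i\ell_i$, where $\ell_i=c_i(X-\beta_iY)$. Choose the $c_i>0$ so that, with $\Delta_{ij}:=|\det(\ell_i,\ell_j)|$, the product $\prod_{j\neq i}\Delta_{ij}$ is independent of $i$. Since $n\geq3$ there is exactly one such choice. So complex conjugation permutes the $\ell_i$.

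The vector with coordinates $\log\Delta_{ij}-(\log D_\beta)/(n(n-1))$ lies in $\XX\otimes\Rr$, which is zero if $n=3$. For $n\geq4$, its inner products with the exponent vectors of the cross ratios are $O(\log D_\beta)$, by \eqref{eq6.4}. Hence $\Delta_{ij}\leq D_\beta^{O(1)}$ in all cases.

By the Cauchy--Binet formula, the positive definite real quadratic form $\sum_i|\ell_i|^2$ has determinant $D_\beta^{O(1)}$. It is at least $1$ on $\Zz^2\setminus\{0\}$, since $\prod_i|\ell_i|\geq1$ there. So its values on a reduced basis of $\Zz^2$ are $D_\beta^{O(1)}$. In this basis, the form $\prod_i\ell_i$ has coefficients $D_\beta^{O(1)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS26} S. Akhtari, J. Shumaker, \emph{A classification of multiply monogenic quartic orders}, arXiv:2608.02983.

\bibitem{AGL26} S. Arango-Pi\~neros, F. Gundlach, R.J. Lemke Oliver, K.J. McGown, W. Sawin, A. Serrano L\'opez, A. Shankar, I. Varma, \emph{Counting number fields of fixed degree by their smallest defining polynomial}, arXiv:2602.06943.

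\bibitem{BEG13} A. B\'erczes, J.-H. Evertse, K. Gy\H{o}ry, \emph{Multiply monogenic orders}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{12} (2013), 467--497.

\bibitem{BEGRS} M. Bhargava, J.-H. Evertse, K. Gy\H{o}ry, L. Remete, A.A. Swaminathan, \emph{Hermite equivalence of polynomials}, arXiv:2109.02932.

\bibitem{BSW1} M. Bhargava, A. Shankar, X. Wang, \emph{Squarefree values of polynomial discriminants I}, Invent. Math. \textbf{228} (2022), 1037--1073; arXiv:1611.09806.

\bibitem{BSW2} M. Bhargava, A. Shankar, X. Wang, \emph{Squarefree values of polynomial discriminants II}, arXiv:2207.05592.

\bibitem{BP89} E. Bombieri, J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{C83} G.V. Chudnovsky, \emph{The Thue--Siegel--Roth--Schmidt theorem for values of algebraic functions}, Proc. Japan Acad. Ser. A \textbf{59} (1983), 281--284.

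\bibitem{C81} S.D. Cohen, \emph{The distribution of Galois groups and Hilbert's irreducibility theorem}, Proc. London Math. Soc. (3) \textbf{43} (1981), 227--250.

\bibitem{D47} F.J. Dyson, \emph{The approximation to algebraic numbers by rationals}, Acta Math. \textbf{79} (1947), 225--240.

\bibitem{E93} J.-H. Evertse, \emph{Estimates for reduced binary forms}, J. Reine Angew. Math. \textbf{434} (1993), 159--190.

\bibitem{E95} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. \textbf{73} (1995), 215--248.

\bibitem{E23} J.-H. Evertse, \emph{Orders with few rational monogenizations}, arXiv:2301.01552.

\bibitem{EG17} J.-H. Evertse, K. Gy\H{o}ry, \emph{Discriminant Equations in Diophantine Number Theory}, New Math. Monogr. 32, Cambridge University Press, 2017.

\bibitem{EG24} J.-H. Evertse, K. Gy\H{o}ry, \emph{Effective reduction theory of integral polynomials of given discriminant, and related topics}, arXiv:2409.02627.

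\bibitem{GS84} A.M. Garsia, D. Stanton, \emph{Group actions on Stanley--Reisner rings and invariants of permutation groups}, Adv. Math. \textbf{51} (1984), 107--201.

\bibitem{O87} H. Osada, \emph{The Galois groups of the polynomials $X^n+aX^l+b$}, J. Number Theory \textbf{25} (1987), 230--238.

\bibitem{RV97} M. Ru, P. Vojta, \emph{Schmidt's subspace theorem with moving targets}, Invent. Math. \textbf{127} (1997), 51--65.

\bibitem{S80} W.M. Schmidt, \emph{Diophantine Approximation}, Lecture Notes in Math. 785, Springer, 1980.

\bibitem{SST} A. Shankar, A. S\"odergren, N. Templier, \emph{Sato--Tate equidistribution of certain families of Artin $L$-functions}, arXiv:1507.07031.

\end{thebibliography}

\end{document}
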